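\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ddiv}{div}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Stable limits of smooth surfaces]{On stable limits of smooth surfaces over $\mathbb{Z}$}
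\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a surface of general type with semi-stable reduction has stable reduction in the sense of Koll\'ar and Shepherd-Barron, in every residue characteristic. Assuming the semi-stable reduction conjecture for surfaces, this gives the stable reduction theorem for canonical surfaces over all of $\mathbb{Z}$. The main step is to prove that all reflexive pluricanonical sheaves of the canonical model are Cohen--Macaulay, although terminal 3-folds need not be Cohen--Macaulay in characteristic $2$, $3$ and $5$. We also answer a question of Arvidsson, Bernasconi and Patakfalvi on the depth of log canonical 3-folds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The stable reduction theorem of Deligne and Mumford \cite{DM69} has two parts. A curve of genus at least $2$ acquires a semi-stable model after a finite extension, and the canonical model of a semi-stable model is a family of stable curves. Both parts hold in every residue characteristic, and the second one is elementary.

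For surfaces, the role of stable curves is played by the \emph{stable surfaces} of Koll\'ar and Shepherd-Barron \cite{KSB88}, and the second part is no longer elementary. One has to know that the special fibre of the canonical model $X$ is $(S_2)$, and that the sheaves $\omega_X^{[m]}$ commute with base change. In characteristic $0$ both statements follow from Kawamata--Viehweg vanishing.

In residue characteristic $p>5$ they follow from the vanishing theorem for log del Pezzo surfaces \cite{ABL22}, which implies that $\Q$-Cartier divisorial sheaves on klt 3-folds are Cohen--Macaulay \cite{BK23}; see \cite[Theorem 10.6]{BMP23}. Arvidsson, Bernasconi and Patakfalvi extended the $(S_2)$-property to all locally stable families of surfaces. They deduced that the moduli stack of stable surfaces is proper over $\Z[1/30]$ if locally stable reduction exists \cite{ABP24}. For $p$ large compared to the volume, see also \cite{HK19, Chu24}.

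The primes dividing $30$ are excluded for a reason. At each of them Kawamata--Viehweg vanishing fails on log del Pezzo surfaces \cite{CT19, Ber21, ABL22}, and there are even terminal 3-folds which are not Cohen--Macaulay \cite{Tot24}. Our main result says that limits of smooth surfaces are not affected by these phenomena.

\begin{theorem}\label{t-main}
Let $R$ be an excellent DVR with perfect residue field of characteristic $p>0$. Let $Y$ be a projective strictly semi-stable $R$-scheme whose generic fibre is a surface of general type. Then the canonical ring of $Y$ is finitely generated, and
$$X=\Proj \bigoplus_{m\geq 0}H^0(Y,\omega_{Y/R}^{\otimes m})\longrightarrow \Spec R$$
is a KSB-stable family. More precisely:
\begin{enumerate}
\item $\omega_{X/R}^{[m]}$ is Cohen--Macaulay for every $m\in\Z$;
\item the special fibre $X_k$ is a stable surface;
\item $\omega_{X/R}^{[m]}|_{X_k}\simeq\omega_{X_k}^{[m]}$ for every $m\in\Z$.
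\end{enumerate}
\end{theorem}

The new cases are $p=2$, $3$ and $5$. In particular, for canonical models of semi-stable families we get a positive answer to the question in \cite[Section 4.3]{ABP24} on the $(S_2)$-condition for $p\leq 5$. The consequence for moduli is the following.

\begin{corollary}\label{c-main}
Assume the existence of semi-stable reduction for surfaces. Then, in every residue characteristic, every canonical surface over the fraction field of a complete DVR with perfect residue field extends to a KSB-stable family after a finite extension.
\end{corollary}

Let us explain the proof. Let $W$ be a minimal model of $Y$, which exists by Takamatsu and Yoshikawa \cite{TY23}, and let $f\colon W\to X$ be the contraction. By duality it is enough to show that $R^if_*\MO_W(mK_W)=0$ for all $i>0$ and all $m\in\Z$. As in \cite{Kaw94, HW19, BK23}, we restrict to the components $S$ of the special fibre, one at a time. The difficulty lies in the components contracted to a point, where no general vanishing theorem is available. We replace it by the following statement. Singularities of class T are recalled in Definition \ref{d-T}.

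\begin{theorem}[See Section \ref{ss-vanishing}]\label{t-vanishing}
Let $(S,D)$ be a projective dlt surface over an algebraically closed field, with $D$ reduced and $K_S+D\equiv 0$. Suppose that
\begin{enumerate}
\item the singularities of $S\setminus D$ are of class T;
\item there is a $\Q$-divisor $Z\equiv H+G$ with support equal to $D$, where $H$ is ample and $G$ is effective and contains no log canonical centre of $(S,D)$.
\end{enumerate}
Let $D^-$ be the union of the components of $D$ with negative coefficient in $Z$. Then
$$H^i\big(S,\MO_S(m(K_S+D)-D^-)\big)=0\quad\text{for all } i>0\text{ and } m\in\Z.$$
\end{theorem}

For these divisors $H^0$ and $H^2$ are easy to control, so the vanishing of $H^1$ amounts to a lower bound for an Euler characteristic. Such a bound is numerical and does not depend on $p$. Smoothness of the generic fibre is what guarantees condition (a).

Our last result goes in the opposite direction. In \cite[Theorem 1.3]{ABP24}, wild elliptic fibres are used to construct log canonical 3-folds which fail to be $(S_3)$ at a point that is not a log canonical centre. It is asked in \cite[Section 5.2]{ABP24} whether the elliptic curve can be replaced by a nodal curve. It can, and the same construction shows that the perfect residue field in \cite[Theorem 1.4]{ABP24} is needed for every $p$.

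\begin{theorem}[See Section \ref{s-counterexample}]\label{t-counterexample}
For every prime $p$, both in characteristic $p$ and in mixed characteristic $(0,p)$, there exist 3-dimensional log canonical singularities $x\in X$ with $\depth\MO_{X,x}=2$ of each of the following kinds.
\begin{enumerate}
\item The residue field of $x$ is algebraically closed, the only log canonical centre of $X$ is a curve, and the exceptional curve of the minimal resolution over its generic point is nodal.
\item The residue field of $x$ is imperfect, and $(X,X_0)$ is log canonical for some effective Cartier divisor $X_0$ through $x$.
\end{enumerate}
\end{theorem}

The article is organised as follows. Section \ref{s-prelims} contains the results on surfaces, including Theorem \ref{t-vanishing}. In Section \ref{s-depth} we construct a suitable minimal model, describe its singularities and prove the vanishing of the higher direct images. Theorem \ref{t-main} and Corollary \ref{c-main} are deduced in Section \ref{s-stable}, and Theorem \ref{t-counterexample} is proven in Section \ref{s-counterexample}.

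\begin{remark}
These results fall short of an unconditional properness theorem. We do not prove semi-stable reduction. We treat only the existence part of the valuative criterion, and only for generic fibres with canonical singularities and no boundary.
\end{remark}

\section{Preliminaries}\label{s-prelims}

\subsection{Basic notation}

\begin{notation}
Until Section \ref{s-counterexample}, $R$ is an excellent DVR with uniformiser $t$, fraction field $K$ and perfect residue field $k$ of characteristic $p>0$. Canonical sheaves of flat $R$-schemes are taken relative to $R$, and $\omega^{[m]}$ is the reflexive hull of $\omega^{\otimes m}$. A divisor is \emph{vertical} if it is supported on the special fibre. We follow \cite{Kol13} for the singularities of the MMP, and we write CM for Cohen--Macaulay.
\end{notation}

A flat projective $R$-scheme $Y$ is \emph{strictly semi-stable} if it is regular, $Y_K$ is smooth and geometrically connected, and $Y_k$ is a reduced snc divisor. A \emph{canonical surface} is a projective surface with ample canonical class which geometrically has at worst rational double points. A \emph{stable surface} is a projective, geometrically slc surface with ample canonical class.

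\begin{definition}
A flat projective morphism $X\to\Spec R$ is a \emph{KSB-stable family} if its fibres are stable surfaces and the sheaves $\omega_X^{[m]}$ commute with base change for all $m$.
\end{definition}

The last condition holds as soon as the restrictions of $\omega_X^{[m]}$ to the fibres are $(S_2)$; see \cite[Section 3]{HK04}.

In the rest of this section, surfaces are defined over an algebraically closed field of any characteristic. We use the MMP for surfaces and the following two results.

\begin{theorem}[{\cite[Theorems 3.3 and 5.2]{Tan18}}]\label{t-tanaka}
Let $g\colon S\to T$ be a projective morphism from a normal surface, and let $\Theta$ be an effective $\Q$-divisor such that $K_S+\Theta$ is $\Q$-Cartier.
\begin{enumerate}
\item Suppose that $(S,\Theta)$ is klt and $\dim g(S)\geq 1$. If $N$ is a $\Z$-divisor such that $N-(K_S+\Theta)$ is $g$-nef and $g$-big, then $R^ig_*\MO_S(N)=0$ for $i>0$.
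\item Suppose that $g_*\MO_S=\MO_T$ and that $-(K_S+\Theta)$ is $g$-nef and $g$-big. Then the non-klt locus of $(S,\Theta)$ meets every fibre of $g$ in a connected, possibly empty, set.
\end{enumerate}
\end{theorem}

\subsection{Log terminal surface singularities}\label{ss-klt}

We recall from \cite[Section 3.3]{Kol13} that a klt surface singularity $P\in S$ is rational and $\Q$-factorial. The exceptional divisor of its minimal resolution $\mu\colon\widetilde S\to S$ is either a chain, or a star with three branches whose determinants are $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. We say that $P$ has \emph{type} $\frac1r(1,a)$ if its dual graph is that of the corresponding complex cyclic quotient. If $(S,D)$ is plt at a point $P$ of a reduced curve $D$, then the extended dual graph is that of $\big(\frac1r(1,a),\,\{w=0\}\big)$, where $z,w$ are the coordinates of weights $1,a$. The different on $D$ has coefficient $1-\frac1r$ at $P$.

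We write $K_{\widetilde S}+\Delta=\mu^*K_S$.

\begin{definition}\label{d-T}
A klt surface singularity is \emph{of class T} if it is a rational double point, or if it has type $\frac1r(1,a)$ with $r\mid (a+1)^2$.
\end{definition}

The next lemma concerns only dual graphs. It is familiar from characteristic $0$ (compare \cite{LW86} and \cite[Section 3]{KSB88}), and we include a proof.

\begin{lemma}\label{l-T}
If $\Delta^2\in\Z$, then $P$ is of class T.
\end{lemma}

\begin{proof}
\step{The graph is a chain.} Let $E_1,\dots,E_s$ be the chain, of type $\frac1r(1,a)$, and let $0<a,a'<r$ satisfy $aa'\equiv1 \bmod r$. Put $\Lambda=\sum E_i-\Delta$. Its coefficients at the two ends are $(1+a)/r$ and $(1+a')/r$. By adjunction, $-\Lambda\cdot E_i$ is the number of ends equal to $E_i$. Hence $\Lambda^2=-(2+a+a')/r$. Since $\Lambda^2-\Delta^2\in\Z$, we find that $r$ divides $2+a+a'$. Multiplying by $a$ gives $r\mid(a+1)^2$.

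\step{The graph is a star.} Let $n_1,n_2,n_3$ be the determinants of the branches, and define $N$ by $1/N=\sum 1/n_i-1$. Thus $N=n$, $6$, $12$ or $30$. Contract the branches, and let $C$ be the image of the central curve. Then $(K+C)\cdot C=-1/N$ and $C^2=-b+\sum q_i/n_i$ for some integers $b$ and $0<q_i<n_i$. In all four cases $u:=-NC^2$ is a positive integer. The coefficient of the central curve in $\Delta$ is $1-1/u$. If $\Delta_i$ denotes the discrepancy divisor of the $i$-th branch, we obtain
$$N\Delta^2=-\frac{(u-1)^2}{u}+N\sum_i\Delta_i^2 .$$
The last term is an integer, because $n_i\Delta_i^2\in\Z$, and $\Delta_i=0$ when $n_i=2$. Therefore $u=1$, and the central curve does not appear in $\Delta$. As $\Delta$ is effective and $-\Delta$ is $\mu$-nef, this forces $\Delta=0$.
\end{proof}

\subsection{Riemann--Roch on log terminal surfaces}

Let $N$ be a $\Z$-divisor on a projective klt surface $S$, and put $\widetilde N=\lceil\mu^*N-\Delta\rceil$. Then $\widetilde N\geq\lfloor\mu^*N\rfloor$, so $\mu_*\MO(\widetilde N)=\MO_S(N)$. Moreover $R^1\mu_*\MO(\widetilde N)=0$ by Theorem \ref{t-tanaka}(a). Riemann--Roch on $\widetilde S$ gives
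\begin{equation}\label{eq-RR}
\chi(S,\MO_S(N))=\chi(S,\MO_S)+\tfrac12N\cdot(N-K_S)+\sum_Pc_P(N),
\end{equation}
where $c_P(N)$ depends only on the dual graph of $P$ and on the fractional part of $\mu^*N$ over $P$. It vanishes if $N$ is Cartier at $P$.

In particular, $c_P(N)$ can be computed on the complex singularity with the same graph. On $\frac1r(1,a)$, the sheaf of functions of weight $-j$ contributes
$$c(j)=\frac1r\sum_{\zeta^r=1,\ \zeta\neq1}\frac{\zeta^j-1}{(1-\zeta)(1-\zeta^a)};$$
see \cite[Section 8]{Rei87}. The divisor $mK_S$ corresponds to $j=m(1+a)$, and $m(K_S+D)$ with $D=\{w=0\}$ corresponds to $j=m$. At an $A_1$-point, a divisor which is not Cartier contributes $-\frac14$.

\begin{lemma}\label{l-contributions}
Let $m\in\Z$.
\begin{enumerate}
\item If $P$ is of class T, then $c_P(mK_S)=0$.
\item If $(S,D)$ is plt at a point $P\in D$ of type $\frac1r(1,a)$, then
$$c_P(m(K_S+D))\geq-\frac{\overline m\,(r-\overline m)}{2r},$$
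where $0\leq\overline m<r$ is the residue of $m$ modulo $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is clear for rational double points. Otherwise let $b=1+a$ and $aa'\equiv 1 \bmod r$. Since $r\mid b^2$, we have $a'b\equiv-b \bmod r$. Now
$$c((m+1)b)-c(mb)=-\frac1r\sum_\zeta\zeta^{mb}\Big(\frac1{1-\zeta}+\frac1{1-\zeta^a}-1\Big).$$
The substitution $\zeta\mapsto\zeta^{-a'}$ fixes $\zeta^{mb}$ and changes $1/(1-\zeta^a)$ into $1/(1-\zeta^{-1})$. As $1/(1-\zeta)+1/(1-\zeta^{-1})=1$, the sum is zero. We conclude from $c(0)=0$.

(b) We may assume $m=\overline m$. For $1\leq l\leq r$ we have $\sum_\zeta\zeta^l/(1-\zeta)=l-\frac{r+1}2$. Define $l_j\in\{1,\dots,r\}$ by $al_j\equiv j \bmod r$. Then
$$-rc(m)=\sum_{j=0}^{m-1}\sum_\zeta\frac{\zeta^j}{1-\zeta^a}=\sum_{j=0}^{m-1}\Big(l_j-\frac{r+1}2\Big)\leq\sum_{j=0}^{m-1}\Big(r-j-\frac{r+1}2\Big)=\frac{m(r-m)}2,$$
because the $l_j$ are distinct.
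\end{proof}

\subsection{A vanishing theorem for log Calabi--Yau surfaces}\label{ss-vanishing}

We will use the following perturbation both here and in Section \ref{s-depth}. Let $(S,D)$ be a dlt surface with $D$ reduced, let $Z$ be a $\Q$-divisor with support $D$, and let $G\geq0$ contain no log canonical centre of $(S,D)$. Write $D=D^++D^-$ according to the signs of the coefficients of $Z$. For a small rational number $\varepsilon>0$, put
$$\Theta=D^+-\varepsilon Z+\varepsilon G,\qquad N=m(K_S+D)-D^-.$$
The pair $(S,D+\varepsilon G)$ is dlt, and we have $0\leq\Theta\leq D+\varepsilon G$ and $\lfloor\Theta\rfloor=0$. Hence $(S,\Theta)$ is klt. By construction,
\begin{equation}\label{eq-perturb}
N-(K_S+\Theta)=(m-1)(K_S+D)+\varepsilon(Z-G).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t-vanishing}]
We keep the notation above. By \eqref{eq-perturb}, the divisor $N-(K_S+\Theta)\equiv\varepsilon H$ is ample.

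\step{Step 1: $D^+$ and $D^-$ are connected, and $D^+$ supports a big divisor.}
Write $Z=Z^+-Z^-$, where $Z^\pm$ is effective with support $D^\pm$. Then $Z^+\equiv H+G+Z^-$ is big and has positive degree on every component of $D^+$. So each connected component of $Z^+$ has positive self-intersection, and there is exactly one by the Hodge index theorem. Next, $-(K_S+\Theta+D^-)\equiv\varepsilon H$ is ample, and the non-klt locus of $(S,\Theta+D^-)$ is $D^-$. By Theorem \ref{t-tanaka}(b), $D^-$ is connected or empty.

\step{Step 2: the case where $D$ is not connected.}
Here $D^+$ and $D^-$ are disjoint and non-empty. As $K_S+D^+\equiv-D^-$, a $(K_S+D^+)$-MMP $\varphi\colon S\to S'$ ends with a Mori fibre space $S'\to C$ on which $\varphi_*D^-$ is relatively ample. Theorem \ref{t-tanaka}(b), applied to $\varphi$ and $(S,D)$, shows that $\varphi(D^+)$ and $\varphi(D^-)$ are disjoint. Since $\varphi_*D^+$ supports a big divisor, $C$ is a curve and $\varphi_*D^+$ also has positive degree on the generic fibre. The degree of $D$ on that fibre is $2$, so both degrees are $1$.

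Let $g\colon S\to C$ be the composition. Then $N$ has degree $-1$ on the generic fibre, so $g_*\MO_S(N)=0$. We also have $R^1g_*\MO_S(N)=0$ by Theorem \ref{t-tanaka}(a). Thus all the cohomology of $N$ vanishes.

\step{Step 3: the shape of $D$.}
From now on $D$ is connected. Its components are smooth, and $S$ is smooth at the nodes of $D$. Consider a component of genus $\gamma$ which contains $\nu$ nodes of $D$ and singular points of $S$ of orders $r_i$. Adjunction gives $2\gamma-2+\nu+\sum(1-1/r_i)=0$. Hence $D$ is one of the following:
\begin{itemize}
\item[(i)] an elliptic curve in the smooth locus of $S$;
\item[(ii)] a rational curve with $(r_i)=(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$;
\item[(iii)] a cycle of at least two rational curves in the smooth locus of $S$;
\item[(iv)] a chain of at least two rational curves, on which the singular points of $S$ are two $A_1$-points on each end component.
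\end{itemize}
In cases (i) and (ii) we have $D^-=0$.

\step{Step 4: $S$ is rational.}
Suppose not. Since $K_S\equiv-D$, the minimal resolution of $S$ is ruled over a curve $C$ of genus $\gamma\geq1$, and the exceptional curves lie in fibres. As $D$ supports a big divisor, it dominates $C$. So we are in case (i), and $D^2>0$ by Step 1. Contract the minimal resolution to a $\mathbb{P}^1$-bundle $S_0\to C$ with fibre $F$. The image $D_0$ of $D$ satisfies $D_0\equiv-K_{S_0}-\alpha F$ for some $\alpha\geq0$. This gives the contradiction
$$0<D^2\leq D_0^2=8(1-\gamma)-4\alpha\leq0.$$
In particular $H^i(S,\MO_S)=0$ for $i>0$.

\step{Step 5: conclusion.}
We have $K_S-N\equiv-D^+$ and $D^+\neq0$, so $H^2(S,\MO_S(N))=0$ by duality. If $N\equiv-D^-$ has a non-zero section, then $N\sim0$ and we are done by Step 4. Otherwise $h^1(S,\MO_S(N))=-\chi(S,\MO_S(N))$, and it is enough to prove that $\chi(S,\MO_S(N))\geq0$. By \eqref{eq-RR} and Lemma \ref{l-contributions}(a),
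$$\chi(S,\MO_S(N))=1-\tfrac12D^+\cdot D^-+\sum_{P\in D}c_P(N).$$

In case (i) this equals $1$. In case (iii) it is non-negative, because $D^+\cdot D^-\leq2$ by Step 1.

In case (ii), let $m_i$ be the residue of $m$ modulo $r_i$. The possible non-zero values of $\sum_i m_i(r_i-m_i)/2r_i$ are
$$4\cdot\tfrac14,\quad 3\cdot\tfrac13,\quad \tfrac14+\tfrac38+\tfrac38,\quad\tfrac12+\tfrac12,\quad\tfrac14+\tfrac13+\tfrac5{12},\quad\tfrac13+\tfrac23,\quad\tfrac14+\tfrac34.$$
All of them equal $1$, and Lemma \ref{l-contributions}(b) gives the claim.

In case (iv), each of the four $A_1$-points contributes $0$ or $-\frac14$. This settles the case $D^-=0$. If $D^-\neq0$, then Step 1 shows that $D^+\cdot D^-=1$ and that each of $D^+$ and $D^-$ contains one end of the chain. The divisor $N$ is Cartier at the $A_1$-points of $D^+$ exactly when $m$ is even, and at those of $D^-$ exactly when $m$ is odd. Hence $\chi(S,\MO_S(N))=1-\frac12-\frac12=0$.
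\end{proof}

\section{Depth of pluricanonical sheaves}\label{s-depth}

\begin{setting}\label{set-Y}
Throughout this section, $R$ is complete and $k$ is algebraically closed. We fix a projective strictly semi-stable $R$-scheme $Y$ such that $Y_K$ is a surface of general type.
\end{setting}

\subsection{Construction of a suitable minimal model}

We use the semi-stable MMP in the following form. For $p\geq5$ it goes back to Kawamata \cite{Kaw94}.

\begin{theorem}[{\cite[Theorem 1.1 and Assumption 5.1]{TY23}}]\label{t-mmp}
There is a $K_Y$-MMP over $R$ which ends with a minimal model $W$. The generic fibre $W_K$ is smooth, the pair $(W,W_k)$ is dlt, $W_k$ is reduced and $(S_2)$, and its irreducible components $S_1,\dots,S_n$ are normal and $\Q$-Cartier.
\end{theorem}

We record some consequences. At a non-closed point of $W_k$, either $W_k$ is regular or $(W,W_k)$ is snc. Hence $W$ is regular outside finitely many closed points. For $S=S_i$, the divisor $D=\sum_{j\neq i}S_j|_S$ is reduced and $K_W|_S\sim K_S+D$. By adjunction \cite[Lemma 4.8]{Kol13}, $(S,D)$ is plt at every point where $(W,W_k)$ is not snc. Thus $(S,D)$ is dlt, and its log canonical centres are log canonical centres of $(W,W_k)$.

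The surface $W_k$ is slc, so $K_W|_{W_k}$ is semi-ample by \cite{Tan16}. As $K_{W_K}$ is semi-ample too, $K_W$ is semi-ample by \cite[Theorem 1.2]{Wit21}. Therefore the canonical ring of $Y$ is finitely generated. We obtain a birational contraction
$$f\colon W\to X$$
onto its $\Proj$, where $X$ is normal, $K_X$ is ample and $K_W\sim_\Q f^*K_X$.

To verify condition (b) of Theorem \ref{t-vanishing}, we first have to modify $Y$.

\begin{proposition}\label{p-good-model}
There are a finite extension $R\subset R'$ of DVRs and a projective strictly semi-stable model $Y'$ of $Y_{K'}$ with the following properties.
\begin{enumerate}
\item The canonical ring of $Y'$ is the base change of the canonical ring of $Y$.
\item On a minimal model $W$ of $Y'$ as in Theorem \ref{t-mmp}, we can number the components of $W_k$ and write
$$K_W\sim_\Q H+G+\sum_{i=1}^na_iS_i,\qquad a_1>\dots>a_n,$$
where $H$ is ample and $G$ is effective and contains no log canonical centre of $(W,W_k)$.
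\end{enumerate}
\end{proposition}

\begin{proof}
Since $K_{Y_K}$ is big, we can write $K_Y\sim_\Q A+G_0+V$, where $A$ is ample, $G_0$ is effective and $V$ is vertical. Consider the function $v\mapsto v(G_0)$ on the cone complex of monomial valuations of $(Y,Y_k)$. It is continuous, and on each cone it is the minimum of finitely many rational linear forms \cite[Sections 2 and 3]{MN15}. Its domains of linearity define a projective toroidal modification $Y_1\to Y$.

Let $G_1$ be the horizontal part of the pull-back of $G_0$ to $Y_1$. The function $v\mapsto v(G_1)$ is linear on each cone of $Y_1$ and vanishes on the rays. So it vanishes identically, which means that $G_1$ contains no stratum of $Y_1$.

Now we apply toroidal semi-stable reduction, which holds in all characteristics (\cite[Chapter IV, \S3]{KKMS}, \cite[Theorem 1.8]{Sai04}). It gives a finite extension $R'$ and a projective toroidal modification $Y'$ of the normalisation of $Y_1\otimes_RR'$, such that $Y'$ is strictly semi-stable. The generic point of a stratum of $Y'$ maps to the generic point of a stratum of $Y_1$. Hence the pull-back $G'$ of $G_1$ contains no stratum of $Y'$.

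The morphism $Y'\to Y\otimes_RR'$ is log \'etale and birational, its target is normal, and both special fibres are reduced. So $\omega_{Y'}$ is the pull-back of $\omega_Y$, and (a) follows. This morphism also carries a relatively ample vertical divisor. Therefore
$$K_{Y'}\sim_\Q A'+G'+V',$$
with $A'$ ample and $V'$ vertical.

Let $\varphi\colon Y'\dashrightarrow W$ be the MMP. It is also a $(K_{Y'}+Y'_k)$-MMP, so it strictly increases the discrepancy of every divisor whose centre lies in the locus that it modifies. Hence $\varphi^{-1}$ is an isomorphism near the generic point of each log canonical centre of $(W,W_k)$, and it maps that point to the generic point of a stratum.

Take an effective ample $\Q$-divisor $H$ on $W$ so small that $A'-\varphi_*^{-1}H$ is ample. Choose an effective $G''\sim_\Q A'-\varphi_*^{-1}H$ containing no stratum of $Y'$, and put $G=\varphi_*(G'+G'')$. Then $G$ contains no log canonical centre, and $K_W\sim_\Q H+G+\varphi_*V'$. Finally, we make the coefficients $a_i$ distinct by adding a small vertical divisor to $H$.
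\end{proof}

\subsection{Singularities of the minimal model}

In the next two lemmas, $(A,\m)$ is the local ring of $W$ at a closed point $P$. We denote by $U$ its punctured spectrum, which is regular, and by $S$ a component of $W_k$ through $P$.

The first lemma is an algebraic form of the fact that $K^2$ is an integer for a complex singularity with a $\Q$-Gorenstein smoothing \cite{LW86}.

\begin{lemma}\label{l-integral}
If $S$ is the only component of $W_k$ through $P$, then $S$ is smooth or of class T at $P$.
\end{lemma}

\begin{proof}
Let $\pi\colon V\to\Spec A$ be the normalised blow-up of an ideal isomorphic to $\omega_A$. It is an isomorphism over $U$, and $\omega_U$ extends to a line bundle $M$ on $V$. Choose $r>0$ such that $\omega_U^{\otimes r}$ is trivial. Then $M^{\otimes r}\simeq\MO_V(F)$ for a Cartier divisor $F$ supported on the projective $k$-scheme $\pi^{-1}(P)$.

Write $\ddiv(t)=S_V+\sum m_iE_i$, where $S_V$ is the strict transform of $S$ and the $E_i$ lie over $P$. As $\ddiv(t)$ is principal, commutativity of the intersection of Cartier divisors gives
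$$0=F^2\cdot\ddiv(t)=F^2\cdot S_V+r^2\sum_im_i\,(M^2\cdot E_i).$$
So $(F^2\cdot S_V)/r^2$ is an integer.

Let $T\to S_V$ be a resolution which is an isomorphism over $S\cap U$, and let $\Delta_T$ be the exceptional $\Q$-divisor with $K_T+\Delta_T\equiv0$ over $S$. By adjunction, $M|_T\simeq\MO_T(K_T+B)$ for an exceptional $\Z$-divisor $B$. Thus $\frac1rF|_T=B-\Delta_T$, and
$$(B-\Delta_T)^2=B^2+2B\cdot K_T+\Delta_T^2$$
is an integer. Hence $\Delta_T^2\in\Z$. Blowing up a point lowers this number by $1$, so the same holds on the minimal resolution. We conclude by Lemma \ref{l-T}.
\end{proof}

Recall that a Noetherian domain is a \emph{splinter} if it is a direct summand of each of its finite extensions. The second lemma is close to results of \cite{PS14, MST22}.

\begin{lemma}\label{l-splinter}
If $\MO_{S,P}$ is a splinter, then $\MO(E)$ is CM for every $\Q$-Cartier $\Z$-divisor $E$ on $\Spec A$.
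\end{lemma}

\begin{proof}
We must show that $M(E):=H^2_\m(\MO(E))=H^1(U,\MO(E))$ is zero. This module has finite length, because $\MO(E)$ is CM on $U$. Let $L$ be the restriction of the line bundle $\MO_U(E)$ to $S\cap U$. There is an exact sequence
$$M(E-S)\to M(E)\xrightarrow{\ \rho\ }H^1(S\cap U,L).$$

We claim that $\rho=0$. Let $\eta\in M(E)$. The divisor $E$ becomes principal on a finite normal cover of $\Spec A$, obtained by extracting a root of an equation of a multiple of $E$. The absolute integral closure of $A$ satisfies $H^2_\m(A^+)=0$, by \cite{HH92} and \cite[Theorem 5.1]{Bha20}. Hence $\eta$ pulls back to zero on some finite cover $\Spec A'$. Let $S'\subset\Spec A'$ be a prime divisor dominating $S$. Then $\rho(\eta)$ pulls back to zero on $S'$. Since $\MO_S\to\MO_{S'}$ splits, we get $\rho(\eta)=0$.

Thus $M(E-S)\to M(E)$ is surjective for every $E$. Choose $s\in\m$ with $\ddiv(s)=rS$. Composing $r$ of these surjections shows that $sM(E)=M(E)$, and Nakayama's lemma gives $M(E)=0$.
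\end{proof}

\begin{proposition}\label{p-W-CM}
For every $m\in\Z$ and every vertical $\Z$-divisor $V$, the sheaf $\MO_W(mK_W+V)$ is CM.
\end{proposition}

\begin{proof}
If $S$ is smooth at $P$, or if the dual graph of $P\in S$ is a chain, then $\MO_{S,P}$ is $F$-regular in every characteristic \cite[Theorem 1.1]{Har98}. It is therefore a splinter \cite{HH94}, and Lemma \ref{l-splinter} applies. By Section \ref{ss-klt}, this covers all points lying on more than one component of $W_k$.

At the remaining points, $S=W_k$ has a rational double point by Lemma \ref{l-integral}. There $W$ is Gorenstein and $mK_W+V$ is Cartier.
\end{proof}

\subsection{Vanishing of the higher direct images}

\begin{setting}
We now replace $R$ and $Y$ by $R'$ and $Y'$, so that $W$ is as in Proposition \ref{p-good-model}(b).
\end{setting}

\begin{proposition}\label{p-direct-images}
We have $R^if_*\MO_W(mK_W)=0$ for all $i>0$ and $m\in\Z$.
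\end{proposition}

\begin{proof}
Put $E_l=mK_W-(S_1+\dots+S_{l-1})$ for $1\leq l\leq n+1$. This defines a filtration
$$\MO_W(mK_W)=\MO_W(E_1)\supset\dots\supset\MO_W(E_{n+1})=t\,\MO_W(mK_W).$$
Fix $l\leq n$, and let $S=S_l$, $D_j=S_j|_S$ and $D=\sum_{j\neq l}D_j$. Define
$$Z=\sum_{j\neq l}(a_l-a_j)D_j.$$
Its support is $D$, and $D^-=\sum_{j<l}D_j$. Restricting the relation of Proposition \ref{p-good-model}(b) to $S$, and using $K_W\equiv_f0$ and $W_k\sim0$, we find
$$Z\equiv_fH|_S+G|_S.$$
Here $G|_S$ is effective and contains no log canonical centre of $(S,D)$.

By Proposition \ref{p-W-CM}, the quotient $\MO_W(E_l)/\MO_W(E_{l+1})$ has depth $2$ at all closed points of $S$. It is therefore determined by its restriction to the regular locus of $W$, and so
$$\MO_W(E_l)/\MO_W(E_{l+1})\simeq\MO_S(N),\qquad N=m(K_S+D)-D^-.$$

We claim that $R^if_*\MO_S(N)=0$ for $i>0$. If $\dim f(S)\geq1$, this follows from \eqref{eq-perturb} and Theorem \ref{t-tanaka}(a). If $f(S)$ is a point, then $K_S+D\equiv0$, and the singularities of $S\setminus D$ are of class T by Lemma \ref{l-integral}. In this case the claim is Theorem \ref{t-vanishing}.

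It follows that $\MO_W(mK_W)/t$ has no higher direct images. Hence multiplication by $t$ is surjective on $R^if_*\MO_W(mK_W)$ for $i>0$. By Nakayama's lemma, the support of this coherent sheaf is disjoint from $X_k$. As $X$ is proper over $R$, the support is empty.
\end{proof}

\begin{corollary}\label{c-X-CM}
For every $m\in\Z$, the sheaf $\omega_X^{[m]}$ is CM.
\end{corollary}

\begin{proof}
By Proposition \ref{p-W-CM}, the Grothendieck dual of $\MO_W(mK_W)$ is a shift of the sheaf $\MO_W((1-m)K_W)$. Apply duality for $f$, together with Proposition \ref{p-direct-images} for $m$ and for $1-m$. We find that
$$R\mathcal{H}om\big(f_*\MO_W(mK_W),\omega_X^\bullet\big)$$
is a shift of the sheaf $f_*\MO_W((1-m)K_W)$. By local duality, $f_*\MO_W(mK_W)$ is CM. It is then reflexive, and it agrees with $\omega_X^{[m]}$ in codimension $1$. So the two sheaves are equal.
\end{proof}

\section{Stable reduction for surfaces of general type}\label{s-stable}

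\begin{proof}[Proof of Theorem \ref{t-main}]
Finite generation of the canonical ring, and the properties (a)--(c), can be checked after a faithfully flat extension of DVRs. So we may assume that $R$ is complete with algebraically closed residue field. By Proposition \ref{p-good-model}(a), we may also replace $Y$ by $Y'$. Finite generation was then shown after Theorem \ref{t-mmp}, and (a) is Corollary \ref{c-X-CM}.

The pair $(X,X_k)$ is crepant to $(W,W_k)$, so it is log canonical. By (a) with $m=0$, the Cartier divisor $X_k$ is $(S_2)$. It is generically reduced, hence reduced. Its codimension $1$ points are regular or nodal by \cite[Theorem 2.31]{Kol13}, and in particular $X$ is Gorenstein at these points. By adjunction \cite[Lemma 4.8]{Kol13}, the normalisation of $X_k$ together with its conductor is log canonical. As $K_{X_k}=K_X|_{X_k}$ is $\Q$-Cartier and ample, this proves (b).

By (a), the sheaf $\omega_X^{[m]}|_{X_k}$ is $(S_2)$. It agrees with $\omega_{X_k}^{[m]}$ outside finitely many points, and (c) follows. Finally, $X_K$ is the canonical model of the smooth surface $Y_K$, so it is a Gorenstein stable surface. Hence $X\to\Spec R$ is KSB-stable.
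\end{proof}

The hypothesis of Corollary \ref{c-main} is the following conjecture.

\begin{itemize}
\item[\textbf{(SSR)}] Let $R$ be a complete DVR with perfect residue field. Every smooth projective geometrically connected surface over $K$ has a projective strictly semi-stable model after a finite extension of $K$.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{c-main}]
In residue characteristic $0$ the statement is classical \cite{KSB88}. Otherwise, let $X_K$ be a geometrically connected canonical surface. After a finite extension of $K$, the minimal resolution of $X_{\overline K}$ is defined over $K$. By (SSR) we may assume that it has a projective strictly semi-stable model $Y$. The canonical model of $Y$ has generic fibre $X_K$, and it is KSB-stable by Theorem \ref{t-main}.
\end{proof}

As Theorem \ref{t-main} controls every $m$, it gives invariance of plurigenera with no divisibility condition.

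\begin{corollary}
In the situation of Theorem \ref{t-main}, for all $m\in\Z$ we have
$$\chi\big(X_k,\omega_{X_k}^{[m]}\big)=\chi(Y_K,\MO_{Y_K})+\tfrac12m(m-1)K_{X_K}^2.$$
Moreover, $h^0(X_k,\omega_{X_k}^{[m]})=h^0(Y_K,\omega_{Y_K}^{\otimes m})$ for all $m\gg0$.
\end{corollary}

\begin{proof}
The sheaf $\omega_X^{[m]}$ is flat over $R$. The first formula follows from Theorem \ref{t-main}(c) and Riemann--Roch on $X_K$. For the second, apply Serre vanishing to each residue class of $m$ modulo the Cartier index of $K_X$.
\end{proof}

\section{Log canonical 3-folds with wild cusps}\label{s-counterexample}

To prove Theorem \ref{t-counterexample}, we twist a family of cusp singularities by a wildly ramified extension which rotates the exceptional cycle. The loss of depth then comes from group cohomology, as in \cite{Fog81}. For the related failure of $(S_2)$ in families of stable 3-folds, see \cite{Kol23}.

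\subsection{The twisting construction}

\begin{setting}\label{set-wild}
In this section $R$ is a complete DVR with uniformiser $t$, whose residue field $k$ has characteristic $p$ and is not necessarily perfect. We let $R'$ be its integral closure in a Galois extension of $K$ with group $\Gamma=\Z/p\Z$, and we assume that $R'$ is not \'etale over $R$.
\end{setting}

Let $V$ be the henselisation of
$$\Spec R[x,y,z]/(xyz+x^4+y^4+z^4)$$
at the closed point of the section $\sigma=\{x=y=z=0\}$. Let $\pi\colon\widetilde V\to V$ be the blow-up of $\sigma$. One of its three symmetric charts is given by $yz+x(1+y^4+z^4)=0$. Thus $\widetilde V$ is essentially smooth over $R$, the exceptional divisor is the triangle $E=\{xyz=0\}\subset\mathbb{P}^2_R$, and $K_{\widetilde V}+E=\pi^*K_V$.

The $3p$-gon is an \'etale $\Gamma$-cover of the triangle. Since $V$ is henselian and $\pi$ is proper, this cover extends to an \'etale $\Gamma$-cover $\widetilde V_1\to\widetilde V$. The preimage $E_1$ of $E$ is the $3p$-gon over $R$. Put
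$$T'=\widetilde V_1\otimes_RR',\qquad A'=H^0(T',\MO_{T'})=H^0(\widetilde V_1,\MO_{\widetilde V_1})\otimes_RR'.$$
The scheme $T'$ is regular, and $A'$ is a normal local domain of dimension $3$. We let $\Gamma$ act diagonally and define
$$T=T'/\Gamma,\qquad F=(E_1\otimes_RR')/\Gamma,\qquad X=\Spec (A')^\Gamma.$$
From now on $x$ denotes the closed point of $X$.

\begin{proposition}\label{p-twist-lc}
The scheme $X$ is log canonical, and its only log canonical centre is the curve $C$ lying over $\sigma$. Over the generic point of $C$, the morphism $T\to X$ is the minimal resolution, and its exceptional curve is geometrically a $3p$-gon. If $t$ is a uniformiser of $R'$, then $(X,X_k)$ is log canonical.
\end{proposition}

\begin{proof}
The morphism $\Spec A'\to V\otimes_RR'$ is \'etale away from $\sigma$, so the canonical class of $\Spec A'$ is trivial. The morphism $\Spec A'\to X$ is \'etale away from $C$, so $K_X$ is $\Q$-Cartier.

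The group $\Gamma$ acts freely on $T'$, and the components of $E_1$ in each orbit are disjoint. Hence $(T,F)$ is snc. Moreover $K_T+F$ is the pull-back of $K_X$, since this can be checked on the \'etale cover $T'$. Every stratum of $F$ dominates $C$, which gives the first assertion.

The generic fibre of $F\to C$ is a twisted form of the $3p$-gon. The divisor $K_T\equiv-F$ is relatively ample, because $-E$ is $\pi$-ample. So the resolution is minimal.

Finally, if $t$ is a uniformiser of $R'$, then $(T,F+T_k)$ is snc, and it is crepant to $(X,X_k)$.
\end{proof}

\subsection{Failure of the $(S_3)$-condition}

\begin{proposition}\label{p-twist-depth}
We have $H^2_x(X,\MO_X)\neq0$.
\end{proposition}

\begin{proof}
The group $\Gamma$ acts freely on the punctured spectrum $U'$ of $A'$. Indeed, it acts freely on the first factor away from $\sigma$, and on the second factor over the generic point of $\Spec R$. As $H^0(U',\MO_{U'})=A'$, the Hochschild--Serre spectral sequence gives an injection
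$$H^1(\Gamma,A')\hookrightarrow H^1(X\setminus\{x\},\MO_X)=H^2_x(X,\MO_X).$$
Restriction to $E_1\otimes_RR'$ is an equivariant retraction of the inclusion $R'\subset A'$. So it is enough to show that $H^1(\Gamma,R')\neq0$.

By the normal basis theorem, $R'$ contains a free $R[\Gamma]$-module of finite colength. The theory of the Herbrand quotient then shows that $H^1(\Gamma,R')$ has the same length as $\widehat H^0(\Gamma,R')=R/\mathrm{Tr}(R')$. The latter module is non-zero, because the extension is not tamely ramified.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-counterexample}]
By Propositions \ref{p-twist-lc} and \ref{p-twist-depth}, we only need suitable extensions as in Setting \ref{set-wild}.

For (a), take $R=\overline{\mathbb{F}}_p[[t]]$ with the extension given by $w^p-w=1/t$. In mixed characteristic, take $R=W(\overline{\mathbb{F}}_p)$ with the subextension of degree $p$ of $K(\zeta_{p^2})/K$.

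For (b), take $R=\mathbb{F}_p(u)[[t]]$ and $R'=R[w]/(w^p-t^{p-1}w-u)$. In mixed characteristic, let $R$ be the completion of $\Z_p[\zeta_p][u]$ at the prime ideal $(1-\zeta_p)$, after localising at that ideal, and let $R'=R[u^{1/p}]$. In both cases a uniformiser of $R$ is a uniformiser of $R'$, and we set $X_0=X_k$.
\end{proof}

\end{document}
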